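\documentclass[10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\theoremstyle{remark}
\newtheorem{nota}[teo]{Remark}

\numberwithin{equation}{section}

\newcommand\Iso{\operatorname{Iso}}
\newcommand\Spin{\operatorname{Spin}}
\newcommand\SO{\operatorname{SO}}
\newcommand\SU{\operatorname{SU}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\Un{\operatorname{U}}
\newcommand\reg{\mathrm{reg}}
\newcommand\ga{\mathfrak{a}}
\newcommand\gc{\mathfrak{c}}
\newcommand\gE{\mathfrak{e}}
\newcommand\gf{\mathfrak{f}}
\renewcommand\gg{\mathfrak{g}}
\newcommand\gh{\mathfrak{h}}
\newcommand\gk{\mathfrak{k}}
\newcommand\gl{\mathfrak{l}}
\newcommand\gm{\mathfrak{m}}
\newcommand\gn{\mathfrak{n}}
\newcommand\gw{\mathfrak{w}}
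\newcommand\gz{\mathfrak{z}}
\newcommand\gu{\mathfrak{u}}
\newcommand\so{\mathfrak{so}}
\newcommand\su{\mathfrak{su}}
\newcommand\gsp{\mathfrak{sp}}
\newcommand\spin{\mathfrak{spin}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\HH{\mathbb{H}}
\newcommand\F{\mathbb{F}}
\newcommand\eps{\varepsilon}

\renewcommand\theenumi{\roman{enumi}}

\begin{document}

\title{On the degree of symmetry of a compact simple Lie group}
\author{Claude}
\date{Autonomous unpublished manuscript}


\thanks{2020 {\it Mathematics Subject Classification}. Primary 53C30, 57S15; Secondary 55P35}

\thanks{{\it Key words and phrases}. Isometry group, bi-invariant metric, normal homogeneous, degree of symmetry, loop space}

\begin{abstract}
A bi-invariant metric on a compact simple Lie group $G$ has an isometry group of dimension $2\dim G$. For $G$ not of type $D_4$ we prove that no Riemannian metric on $G$, or on any closed manifold homotopy equivalent to $G$, has an isometry group of larger dimension, and that only the bi-invariant metrics attain this value. In type $D_4$ the statement fails: the maximum is $70$ instead of $56$, and the extremal metrics are locally products $S^7\times\Spin(7)$. This solves Hsiang's problem on the most symmetric metric for all compact simple Lie groups. The main tool is a splitting theorem for the loop space of a manifold on which a compact group acts with large principal isotropy.
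\end{abstract}

\maketitle

\section{Introduction}\label{introduction}

The isometry group of a compact normal homogeneous space $G/H$ is well understood. Reggiani \cite{Re} showed that the connected affine group of the canonical connection is generated by $G$ and the flows of the $G$-invariant fields. Olmos and Reggiani \cite{OR} showed that this is the connected isometry group, provided the space is locally irreducible and is not a sphere or a real projective space. Thus one knows how symmetric the normal metric is. It is natural to ask whether some other metric on the same manifold can be more symmetric.

This problem goes back to W.-Y.~Hsiang \cite{Hs1}; see also \cite[Chapter VII]{Hs2}. The \emph{degree of symmetry} $N(M)$ of a closed manifold $M$ is the maximum of $\dim\Iso(M)$ over all Riemannian metrics on $M$. Equivalently, it is the largest dimension of a compact Lie group acting smoothly and effectively on $M$. The natural metric is known to realize $N(M)$ for spheres, for the Stiefel manifolds $\SO(n)/\SO(n-2)$ under restrictions on $n$ (Hsiang \cite{Hs1}), and for the flag manifolds $G/T$ (Hauschild \cite{Ha}), among other cases.

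We solve the problem for the basic examples of normal homogeneous spaces, the compact simple Lie groups. Here \emph{simple} means connected with simple Lie algebra.

\begin{teo}\label{main}
Let $G$ be a compact simple Lie group which is not of type $D_4$. Let $M$ be a closed Riemannian manifold homotopy equivalent to $G$, and let $c$ be the codimension of the principal orbits of $\Iso(M)$. Then
$$\dim\Iso(M)\le 2(\dim G-c).$$
Moreover, $\dim\Iso(M)=2\dim G$ if and only if $M$ is isometric to $G$ with a bi-invariant metric.
\end{teo}

The excluded type is a true exception, caused by the octonions.

\begin{teo}\label{D4}
Let $G$ be a compact simple Lie group of type $D_4$ and let $M$ be a closed Riemannian manifold homotopy equivalent to $G$. Then $\dim\Iso(M)\le 70$. If equality holds, then the universal cover of $M$ is the Riemannian product of a round $S^7$ and $\Spin(7)$ with a bi-invariant metric. Equality is attained by a metric on $G$.
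\end{teo}

\begin{cor}\label{degree}
For a compact simple Lie group $G$ one has $N(G)=2\dim G$, except in type $D_4$, where $N(G)=70$. Outside type $D_4$, every closed manifold which is homotopy equivalent but not diffeomorphic to $G$ has smaller degree of symmetry than $G$.
\end{cor}

The closest earlier results concern homogeneous metrics. Ochiai and Takahashi \cite{OT} proved that the connected isometry group of a left-invariant metric on $G$ consists of products of left and right translations. Transitive actions on Lie groups are treated in Onishchik's book \cite{On}. Apart from groups of very small dimension ($\SU(2)$ is classical, and $\SU(3)$ was considered by T.~Watabe), we know of no earlier determination of $N(G)$. The difficulty is that the action need not be transitive, and rational cohomology does not bound its size. For instance, $\SU(n)$ is rationally equivalent to $S^3\times S^5\times\cdots\times S^{2n-1}$, whose degree of symmetry grows at least like $n^3$.

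Our proof rests on the following general result.

\begin{teo}\label{split}
Let $M$ be a closed simply connected manifold whose first real Pontryagin class vanishes. Suppose that a compact connected Lie group $K$ acts almost effectively on $M$, and that $\dim K$ is more than twice the dimension of the principal orbits. Then there are a simply connected space $B$ and a map $q:M\to B$ such that:
\begin{enumerate}
\item $q$ induces isomorphisms on $\pi_2$ and $\pi_3$;
\item $H^j(B;\Q)=0$ for $j>\dim M-4$;
\item $\Omega q:\Omega M\to\Omega B$ has a right homotopy inverse which is an $H$-map.
\end{enumerate}
\end{teo}

The space $B$ is essentially the orbit space of one simple factor of $K$. We find this factor in Section \ref{large}. The use of the Pontryagin class to restrict orbit types is due to W.-C.~and W.-Y.~Hsiang \cite{HH}, and the typical outcome is a multiaxial action in the sense of \cite{Da}, whose orbits are Stiefel manifolds of $k$-frames in $m$-space. The dimension hypothesis forces $m\ge3k$. This is just what is needed to lift to $M$ all maps into $B$ from spaces of category at most two, and (iii) follows (Section \ref{splitting}). In Section \ref{loops} we show that among the simply connected compact simple Lie groups only $\Spin(8)$ admits such a map $q$. Theorems \ref{main} and \ref{D4} are deduced in Section \ref{isometries}.

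\section{Preliminaries}\label{preliminaries}

All actions are smooth; for the basic facts see \cite{Br}. Let a compact connected Lie group $K$ act on a closed connected manifold $M$. We write $L$ for the identity component of a principal isotropy group, and $M_{\reg}$ for the open dense union of the orbits of maximal dimension. Thus $x\in M_{\reg}$ if and only if $(K_x)_0$ is conjugate to $L$.

Let $x\in M$, let $H=(K_x)_0$ and let $S$ be the slice representation at $x$. Moving $x$ along its orbit, we may assume that $L$ is the identity component of a principal isotropy group of $H$ on $S$. Then, up to trivial summands,
\begin{equation}\label{modules}
T_xM\cong\gk/\gh\oplus S\ \text{ as $\gh$-modules},\qquad T_xM\cong\gk/\gl\ \text{ as $\gl$-modules}.
\end{equation}

For a real representation $V$ of a compact Lie algebra $\gh$, put $\beta_V(X,Y)=-\operatorname{tr}(X_VY_V)$. This form is positive semidefinite, and $\beta_\gh$ is minus the Killing form. For a simple algebra $\ga$, let $\nu(\ga)$ be the dual Coxeter number. It equals $n$, $n+1$, $n-2$ for $\su(n)$, $\gsp(n)$, $\so(n)$ ($n\ge5$), and $4,9,12,18,30$ for $\gg_2,\gf_4,\gE_6,\gE_7,\gE_8$. The \emph{index} $\iota(V)$ of a representation of $\ga$ is defined by $\beta_V=\iota(V)\beta_\ga/\nu(\ga)$. It is additive in $V$. The following facts are contained in the tables of \cite{Dy} and \cite{AVE}.

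\begin{lema}\label{small}
The index of a non-trivial real representation of a simple algebra is a positive integer. The irreducible representations of index one are the defining representations $\R^n$ $(n\ge5)$, $\C^n$, $\HH^n$ of $\so(n)$, $\su(n)$, $\gsp(n)$, the representation $\R^7$ of $\gg_2$, and the spin representations $\R^8$ of $\so(7)$ and $\so(8)$. The only other non-trivial irreducible representations with $\iota<\nu/2$ are $\R^{16}$ of $\so(9)$, of index $2$, and $\R^{26}$ of $\gf_4$, of index $3$.
\end{lema}

If $\ga\subset\gk$ are both simple, restriction to $\ga$ multiplies indices by a positive integer $j$, the Dynkin index of $\ga$ in $\gk$. Hence
\begin{equation}\label{ratio}
\beta_\ga=\frac{\nu(\ga)}{j\,\nu(\gk)}\,\beta_\gk|_\ga .
\end{equation}
Also $\nu(\ga)\le\nu(\gk)$. Indeed, $2\nu-2$ is the least dimension of a non-zero adjoint orbit of the complexified algebra, and the minimal orbit of $\gk_\C$ projects onto a non-zero invariant subset of $\ga_\C$.

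\begin{lema}[cf.\ \cite{HH}]\label{p1}
Let $K$ be simple and assume $p_1(M)=0$ in $H^4(M;\R)$. Then, for every $x\in M$, the form $\beta_{T_xM}$ on $\gk_x$ is a multiple of the restriction of $\beta_\gk$.
\end{lema}

\begin{proof}
Let $H=(K_x)_0$. The pull-back of $TM$ to $K/H$ is $K\times_HT_xM$. Up to a non-zero factor, its first Pontryagin class is the image of $\beta_{T_xM}\in H^4(BH;\R)$ in $H^4(K/H;\R)$. In the fibration $K/H\to BH\to BK$ the base is rationally $3$-connected. So the kernel of $H^4(BH;\R)\to H^4(K/H;\R)$ is the image of $H^4(BK;\R)=\R\beta_\gk$.
\end{proof}

\section{Actions with large isotropy}\label{large}

Throughout this section $M$ is closed and simply connected, and $p_1(M)=0$ in $H^4(M;\R)$.

Let $\gk$ be simple and let $\gl\subset\gk$ be a subalgebra. Write the normalizer of $\gl$ as an orthogonal sum of ideals $\gl\oplus\gw$, and let $\gz(\gw)$ be the center of $\gw$. We define the \emph{excess} of the pair by
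$$\eps(\gk,\gl)=2\dim\gl+\dim\gw+\dim\gz(\gw)-\dim\gk .$$
Note that $\eps(\gk,0)=0$. The excess controls the size of an arbitrary action.

\begin{lema}\label{count}
Let $K=K_0\times K_1\times\cdots\times K_s$ act almost effectively on $M$, where $K_0$ is a torus and the other factors are simple and simply connected. Let $\gl_i$ be the principal isotropy algebra of $K_i$ and let $\eps_i=\eps(\gk_i,\gl_i)$. Then
\begin{equation}\label{excess}
\dim K-2\dim K/L\le\eps_1+\cdots+\eps_s-\dim K_0 .
\end{equation}
Suppose that $\eps_i<0$ whenever $\gl_i\ne0$. Then $\dim K\le2\dim K/L$. If in addition $\dim K=2\dim M$, then $M$ is a compact semisimple Lie group $A$, and $K=A\times A$ acts by left and right translations.
\end{lema}

\begin{proof}
Since $K_i$ is normal in $K$, we may take $\gl_i=\gl\cap\gk_i$. Moreover $\gl\cap\gk_0=0$. Let $\gl'$ be the orthogonal complement of $\gl_1\oplus\cdots\oplus\gl_s$ in $\gl$, for a bi-invariant product metric. Its projection $\gc_i$ to $\gk_i$ lies in $\gw_i$. Each simple ideal of $\gl'$ projects non-trivially to at least two of the $\gk_i$, and the center of $\gl'$ embeds in $\bigoplus\gz(\gc_i)$. Therefore
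$$2\dim\gl'\le\sum_i\big(\dim\gc_i+\dim\gz(\gc_i)\big).$$
The abelian algebra $\gz(\gc_i)$ acts on $\gw_i/\gc_i$ with kernel inside $\gz(\gw_i)$. Hence $\dim\gz(\gc_i)-\dim\gz(\gw_i)\le\frac12\dim(\gw_i/\gc_i)$. So the $i$-th term of the sum is at most $\dim\gw_i+\dim\gz(\gw_i)$, with equality only if $\gc_i=\gw_i$. This gives \eqref{excess}, whose left side is $2\dim\gl-\dim\gk$.

In the last case of the statement $K$ is transitive and all the inequalities are equalities. Thus $K_0$ is trivial, $\gl_i=0$, $\gc_i=\gk_i$, and $\gl$ is semisimple with each simple ideal projecting onto exactly two factors. So the factors of $\gk$ come in isomorphic pairs and $\gl$ is the sum of the diagonals. As $M$ is simply connected, the claim follows.
\end{proof}

We call a non-zero subalgebra $\gh$ of a simple algebra $\gk$ \emph{ample} if $\beta_\gh-\frac12\beta_\gk|_\gh$ is positive definite. By \eqref{ratio} and the inequality following it, this means that $\gh$ is semisimple and that each of its simple ideals $\ga$ has Dynkin index one and satisfies $\nu(\ga)>\nu(\gk)/2$.

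\begin{lema}\label{ample}
Up to automorphisms of $\gk$, the proper ample subalgebras are the following ones, with their standard embeddings.
\begin{enumerate}
\item In $\su(m)$, $m\ge3$: $\su(n)$ with $n>m/2$, and $\gsp(n)$ with $m=2n,2n+1$.
\item In $\gsp(m)$, $m\ge2$: $\gsp(n)$ with $n\ge m/2$, and $\gsp(n)\oplus\gsp(n)$ with $m=2n$.
\item In $\so(m)$, $m\ge7$: $\so(n)$ with $n>m/2+1$, $\su(n)$ with $m=2n,2n+1$, $\gg_2$ with $m\le9$, and $\spin(7)\subset\so(8)$ with $8\le m\le11$.
\item $\su(3)\subset\gg_2$;\ \ $\so(7),\so(8),\so(9)\subset\gf_4$;\ \ $\so(9),\so(10),\gf_4\subset\gE_6$;\ \ $\so(12),\gE_6\subset\gE_7$;\ \ $\gE_7\subset\gE_8$.
\end{enumerate}
\end{lema}

\begin{proof}
Let $\gk$ be classical and let $\ga$ be simple and ample. The defining representation $V$ of $\gk$ has index one for $\ga$. So it is the sum of a trivial representation and a single irreducible one $V_\ga$ of index one, which must carry a complex or quaternionic structure if $V$ does. Lemma \ref{small} and the inequality $\nu(\ga)>\nu(\gk)/2$ give the simple algebras in (i)--(iii). A second ample ideal $\ga'$ commuting with $\ga$ acts on $V_\ga$ through the centralizer of $\ga$ in $\gk$, and this action is abelian in the listed cases. So $V_{\ga'}\perp V_\ga$. But $\dim V_\ga\ge\frac12\dim V$, with equality only for $\gsp(n)\subset\gsp(2n)$.

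For exceptional $\gk$, the simple subalgebras in (iv) are read off from Dynkin's list \cite{Dy}. Their centralizers are $0$, $\gu(1)$ or $\su(2)$, and contain no ample subalgebra.
\end{proof}

\begin{prop}\label{table}
Let a simple group $K$ act non-trivially on $M$, with $\gl\neq0$ and $\eps(\gk,\gl)\ge0$. Then $\beta_\gl=\kappa\,\beta_\gk|_\gl$ for a constant $\kappa>\frac12$, and $(\gk,\gl)$ is, up to isomorphism, in the following table, where $k\geq1$.
\end{prop}

\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{c|l|l|l}
&$\gk\supset\gl$&$\gw$&$\eps$\\ \hline
1&$\so(m)\supset\so(m-k)$, $m\ge3k+1$, $m\ge7$&$\so(k)$&$\frac12(m-k)(m-3k-1)+\delta_{k,2}$\\
2&$\su(m)\supset\su(m-k)$, $m\ge3k$&$\gu(k)$&$(m-k)(m-3k)$\\
3&$\gsp(m)\supset\gsp(m-k)$, $m\ge3k$&$\gsp(k)$&$(m-k)(2m-6k+1)$\\ \hline
4&$\gsp(2n)\supset\gsp(n)\oplus\gsp(n)$, $n\geq 1$&$0$&$2n$\\
5&$\su(2n)\supset\gsp(n)$, $n\ge2$&$0$&$2n+1$\\
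6&$\so(7)\supset\gg_2$,\ $\so(8)\supset\gg_2$,\ $\so(9)\supset\spin(7)$&$0$&$7,\ 0,\ 6$\\
7&$\gg_2\supset\su(3)$,\ $\gE_6\supset\gf_4$&$0$&$2,\ 26$\\
8&$\gf_4\supset\so(8)$,\ $\gf_4\supset\so(9)$&$0$&$4,\ 20$\\ \hline
9&$\so(2n)\supset\su(n)$, $n\ge5$&$\gu(1)$&$n$\\
10&$\gE_6\supset\so(10)$,\ $\gE_7\supset\gE_6$&$\gu(1)$&$14,\ 25$\\
11&$\gE_7\supset\so(12)$,\ $\gE_8\supset\gE_7$&$\su(2)$&$2,\ 21$
\end{tabular}
\end{center}

\begin{proof}
At a principal point, $\beta_{T_xM}=\beta_\gk|_\gl-\beta_\gl$. By Lemma \ref{p1}, $\beta_\gl=\kappa\beta_\gk|_\gl$ for some $\kappa\ge0$. We estimate $\kappa$ by means of the usual bound for the Casimir operator (cf.\ \cite{WZ}).

Let $\gn=\gl\oplus\gw$ and let $\gm$ be its orthogonal complement for $\beta_\gk$. Take orthonormal bases $\{e_a\}$ of $\gn$ and $\{f_b\}$ of $\gm$. For a unit vector $X\in\gm$,
$$1=\sum_a|[X,e_a]|^2+\sum_b|[X,f_b]|^2,\qquad \sum_b|[X,f_b]_\gn|^2=\sum_a|[X,e_a]|^2 .$$
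So $\sum_a|[X,e_a]|^2\le\frac12$, with equality only if $[X,\gm]\subset\gn$. Summing over $X=f_b$ gives
$$(1-\kappa)\dim\gl+\dim\gz(\gw)+r\le\tfrac12\dim\gm ,$$
where the contribution $r\ge 0$ of $[\gw,\gw]$ is positive unless $\gw$ is abelian. Since $\dim\gm=\dim\gl+\dim\gz(\gw)-\eps$, we obtain
$$(2\kappa-1)\dim\gl\ge\eps+\dim\gz(\gw)+2r .$$
Thus $\kappa\ge\frac12$ and $\gl$ is semisimple. If $\kappa=\frac12$, then $\gw=0$ and $(\gk,\gl)$ is a symmetric pair with $\dim\gl=\dim\gm$. By Cartan's list, the only such pairs are $(\so(p+q),\so(p)\oplus\so(q))$ with $(p-q)^2=p+q$ and $p>q\ge3$. For these, the ratio $\beta_\gl/\beta_\gk$ is different on the two summands. Hence $\kappa>\frac12$ and $\gl$ is ample.

It remains to compute the excess for the pairs of Lemma \ref{ample}. For the block embeddings it is given by the formulas in rows 1--3, and $\eps\geq0$ yields the stated ranges. Triality carries $\spin(7),\su(4)\subset\so(8)$ to row 1. The remaining pairs missing from the table are
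\begin{gather*}
\su(2n+1)\supset\gsp(n)\ (n\ge2),\quad \so(2n+1)\supset\su(n),\quad \so(9)\supset\gg_2,\\
\so(10)\supset\spin(7),\quad\so(11)\supset\spin(7),\quad\gf_4\supset\so(7),\quad\gE_6\supset\so(9).
\end{gather*}
Their excesses are $2-2n$, $-n$, $-6$, $-1$, $-10$, $-8$, $-4$, respectively.
\end{proof}

We now isolate the two properties of these actions that will be used. Let $K$ be any compact connected group acting on $M$. The group $W=N_K(L)_0/L$ acts freely on $K/L$ from the right. For $x\in M$, with $H=(K_x)_0$ and slice $S$, let $S_{\reg}\subset S$ be the union of the $H$-orbits of maximal dimension. We call the action \emph{thin} if the following conditions hold.

\begin{itemize}
\item[(T1)] For every $x$, the complement of $S_{\reg}$ in $S$ has codimension at least $5$, and there is $y\in S_{\reg}$ such that $H_y$ is connected and the inclusion $H\cdot y\subset S_{\reg}$ is a homotopy equivalence.
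\item[(T2)] $K/L$ is $3$-connected and not a point, and there is a $W$-equivariant map from the join $W*W*W$ to $K/L$.
\end{itemize}

\begin{prop}\label{thin}
In the situation of Proposition \ref{table}, with $K$ simply connected, the action is thin.
\end{prop}

\begin{proof}
We first prove (T1). By Lemma \ref{p1}, $\beta_{T_xM}$ is a multiple of $\beta_\gk|_\gh$. Restricting to $\gl$ and using \eqref{modules}, we see that the factor is $1-\kappa$. Using \eqref{modules} again, we get
$$\beta_S=\beta_\gh-\kappa\,\beta_\gk|_\gh .$$
As $\beta_S\ge0$, the algebra $\gh$ is ample. If $\gh$ is not simple, then $\gh=\gsp(n)\oplus\gsp(n)\subset\gsp(2n)$, and the table forces $\gl=\gh$. In this case $S$ is trivial and there is nothing to prove.

Let $\gh$ be simple. Since $\beta_\gk|_\gh\ge\beta_\gh$, we have $\beta_S\le(1-\kappa)\beta_\gh$, and so $\iota(S)<\nu(\gh)/2$. We discard the trivial summand of $S$. By Lemma \ref{small}, the non-zero possibilities are the following.
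\begin{itemize}
\item[(a)] $S$ is a sum of $j<\nu(\gh)/2$ copies of a defining representation, or $S$ is $\R^7$ for $\gg_2$, $\R^8$ or $2\R^8$ for $\so(7)$, or $\R^{16}$ for $\so(9)$. (By triality we count the spin representations of $\so(8)$ as defining ones.) Here $S_{\reg}$ is the set of linearly independent tuples. It retracts onto the Stiefel manifold of orthonormal tuples, on which $H$ is transitive.
\item[(b)] $S=\R^7\oplus\R^8$ for $\so(7)$, or $S$ is a sum of two inequivalent representations $\R^8$ of $\so(8)$. Here $S_{\reg}$ consists of the pairs of non-zero vectors. It retracts onto the orbit $S^6\times S^7$ or $S^7\times S^7$.
\item[(c)] $S=\R^{26}$ for $\gf_4$. Here $S_{\reg}$ is the set of traceless Hermitian octonionic $3\times3$ matrices with distinct eigenvalues. It is the product of $F_4/\Spin(8)$ and an open Weyl chamber.
\item[(d)] $S=\R^{16}\oplus\R^9$ for $\so(9)$. Then $\gl=\gg_2$, so $\gk$ is $\so(7)$ or $\so(8)$ by the table. This contradicts $\gh\subset\gk$.
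\end{itemize}
In (a)--(c) the orbit in question is simply connected, so its isotropy group is connected. For $j$ copies of $\F^n$, $\F=\R,\C,\HH$, the complement of $S_{\reg}$ has codimension $(n-j+1)\dim_\R\F\ge5$. In the other cases the codimension is at least $7$. This proves (T1).

For all pairs in the table, $L$ is simply connected and its simple factors have Dynkin index one. So $\pi_3(L)\to\pi_3(K)$ is onto and $K/L$ is $3$-connected. In rows 1--3, $K/L$ is the Stiefel manifold of $m\times k$ matrices with orthonormal columns, and $W=\SO(k),\Un(k),\Sp(k)$ acts by right multiplication. Since $m\ge3k$, we can define
\begin{equation}\label{join}
t_1w_1+t_2w_2+t_3w_3\longmapsto
\begin{pmatrix}\sqrt{t_1}\,w_1\\ \sqrt{t_2}\,w_2\\ \sqrt{t_3}\,w_3\\0\end{pmatrix},
\end{equation}
and this map is equivariant.

In the other rows we use obstruction theory. The quotient $(W*W*W)/W$ has dimension $2\dim W+2$, so it suffices that $K/L$ be $(2\dim W+1)$-connected. This is already known when $\dim W\le1$. In row 11 we have $\pi_j(K)=0$ for $4\le j\le7$ and $\pi_j(L)=0$ for $4\le j\le6$ (see \cite{Mi}), and $\pi_3(L)\to\pi_3(K)$ is an isomorphism. So $K/L$ is $7$-connected, as required.
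\end{proof}

\section{Splitting the loop space}\label{splitting}

\begin{prop}\label{construction}
Let $K$ act thinly on a closed simply connected manifold $M$. Then there are a simply connected space $B$, of the homotopy type of a CW complex, and a map $q:M\to B$ such that:
\begin{enumerate}
\item $q$ induces isomorphisms on $\pi_2$ and $\pi_3$;
\item $H^*(B;\Q)\cong H^*(M_{\reg}/K;\Q)$; in particular, $H^j(B;\Q)=0$ for $j>\dim M-\dim K/L$;
\item $\Omega q$ has a right homotopy inverse which is an $H$-map.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the space $B$.} By (T1), $\Sigma=M\setminus M_{\reg}$ is a closed set which is a finite union of submanifolds of codimension at least $5$. So the inclusion $i:M_{\reg}\to M$ induces isomorphisms on $\pi_j$ for $j\le3$.

Let $N=N_K(L)$. Then $M_{\reg}=K\times_N(M_{\reg})^L$, and this space is finitely covered by $K\times_{N_0}(M_{\reg})^L$. Since $M_{\reg}$ is simply connected, for any component $F$ of $(M_{\reg})^L$ we get
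\begin{equation}\label{regular}
M_{\reg}=K\times_{N_0}F=(K/L\times F)/W .
\end{equation}
The group $W$ acts on $F$ with finite isotropy groups, and $F/W=M_{\reg}/K$. Let $E$ be a contractible free $W$-complex, and put
$$B=(F\times E)/W,\qquad \widehat M=(K/L\times F\times E)/W .$$
The natural map $\pi:B\to M_{\reg}/K$ is an isomorphism in rational cohomology, which gives (ii).

The projection $\widehat M\to B$ is the bundle with fiber $K/L$ associated to the principal $W$-bundle $F\times E\to B$. The projection $\widehat M\to M_{\reg}$ is a bundle with contractible fiber $E$. Composing a section of the latter with the former, we obtain a map $b:M_{\reg}\to B$ such that $\pi\circ b$ is the orbit map. As $K/L$ is $3$-connected, $b$ induces isomorphisms on $\pi_j$ for $j\le3$.

\smallbreak
\emph{Step 2: $B$ is locally aspherical over $M/K$.} Let $U\cong K\times_{K_x}S$ be a tube around an arbitrary orbit, and let $B_U=\pi^{-1}(U/K)$. The space $U_{\reg}=U\cap M_{\reg}$ is finitely covered by $K\times_HS_{\reg}$. By (T1), this cover is homotopy equivalent to its subspace $K\times_H(H\cdot y)\cong K/L$. Over $B_U$, the bundle $\widehat M\to B$ has total space homotopy equivalent to $U_{\reg}$. Hence the inclusion of its fiber $K/L$ induces isomorphisms on $\pi_j$ for $j\ge2$. Since $K/L$ is simply connected, $\pi_j(B_U)=0$ for all $j\ge2$.

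Give $M$ an invariant metric and $M/K$ the orbital distance. Define the \emph{size} of a map into $B$ as the diameter of the image of its composite with $\pi$. Cover $M/K$ by finitely many small tubes and take a Lebesgue number of this cover. We conclude that for every $\eta>0$ there is $\delta(\eta)\in(0,\eta)$ with the following property: if $j\ge2$, every map $S^j\to B$ of size less than $\delta(\eta)$ extends to a map $D^{j+1}\to B$ of size less than $\eta$.

\smallbreak
\emph{Step 3: extension of $b$ over $\Sigma$.} The pair $(M,\Sigma)$ is triangulable, because the orbit types form a Whitney stratification \cite{Ve}. So the identity of $M_{\reg}$ is homotopic to a map with image in a compact set $C\subset M_{\reg}$.

Let $d=\dim M$, $\eta_d=1$ and $\eta_j=\frac13\delta(\eta_{j+1})$ for $2\le j<d$. Take a smooth triangulation of $M$ of mesh less than $\eta_2$, so fine that no simplex meets both $C$ and $\Sigma$. By general position we may assume that its $2$-skeleton misses $\Sigma$. Put $q=b$ on all simplices which miss $\Sigma$.

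Suppose that $q$ has been defined on the $j$-skeleton, $j\ge2$, with size less than $\eta_j$ on each simplex. On the boundary of a $(j+1)$-simplex its size is then less than $2\eta_j$. By Step 2, $q$ extends over the remaining $(j+1)$-simplices with size less than $\eta_{j+1}$. By induction we obtain $q:M\to B$ with $q|_C=b|_C$. Therefore $q\circ i\simeq b$, and (i) follows.

\smallbreak
\emph{Step 4: lifting.} Let $Z$ be a CW complex of category at most two, that is, a union of three open sets which are contractible in $Z$. Let $f:Z\to B$ be any map. The pull-back $P$ of the principal bundle $F\times E\to B$ is trivial over each of the three sets. Local trivializations and a partition of unity give an equivariant map $P\to W*W*W$. By (T2) we get an equivariant map $P\to K/L$, that is, a lift of $f$ to $\widehat M$. Thus $f$ lifts up to homotopy through $b$, and hence through $q$.

Take for $Z$ the projective plane $P_2$ of $\Omega B$, and for $f$ the canonical map $P_2\to B$. The space $P_2$ is the mapping cone of a map from $\Omega B*\Omega B$ to the suspension of $\Omega B$, so it has category at most two. By Stasheff \cite{St}, the canonical map $\sigma:\Omega B\to\Omega P_2$ is an $H$-map and $\Omega f\circ\sigma\simeq\mathrm{id}$. If $\tilde f:P_2\to M$ is a lift of $f$, then $\Omega\tilde f\circ\sigma$ is the map required in (iii).
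\end{proof}

\begin{proof}[Proof of Theorem \ref{split}]
Pass to a finite cover of $K$ as in Lemma \ref{count}. By \eqref{excess}, some simple factor $K_i$ has $\eps_i>0$, and hence $\gl_i\ne0$. By Proposition \ref{thin} it acts thinly, and its principal orbits have dimension at least $4$. Now apply Proposition \ref{construction} to $K_i$.
\end{proof}

\section{The loop space of a simple Lie group}\label{loops}

In this section $G$ is compact, simple and simply connected. The \emph{exponents} of $G$ are the numbers $e$, counted with multiplicity, for which $\pi_{2e+1}(G)\otimes\Q\ne0$. We shall use the following known facts; see also the survey \cite{Mi}. We write $\mathcal P^1$ for the first Steenrod power, with $\mathcal P^1=Sq^2$ if $p=2$.

\begin{itemize}
\item[(A)] The ring $H_*(\Omega G;\Z)$ is commutative, torsion free and concentrated in even degrees \cite{Bo}. Suppose that $H_*(G;\Z)$ has no $p$-torsion. Then $H^*(G;\F_p)$ is exterior, and $H_*(\Omega G;\Z_{(p)})$ is polynomial, with one generator of degree $2e+1$, respectively $2e$, for each exponent $e$. The cohomology suspension identifies the indecomposables $QH^{2e+1}(G;\F_p)$ with the primitives $PH^{2e}(\Omega G;\F_p)$.
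\item[(B)] The standard generators of $H^*(\SU(n);\F_p)$ satisfy $\mathcal P^1x_{2e+1}=e\,x_{2e+2p-1}$ \cite{BS}. For odd $p$, the classes $x_{2e+1}$ with $e$ odd restrict to free generators for $\Sp(n)$ and $\Spin(2n+1)$, where $e\le2n-1$. The same holds for $\Spin(2n)$, where $e\le2n-3$, after adding one more generator, of exponent $n-1$.
\item[(C)] Let $G$ be exceptional. Every exponent other than $1$ is a prime, except for $4$ and $8$ in $E_6$ and $9$ in $E_7$. If a prime $p$ is an exponent, then $G$ has no $p$-torsion and $\mathcal P^1x_3$ generates $QH^{2p+1}(G;\F_p)$ \cite{MT}.
\item[(D)] $\pi_{10}(\Spin(10))=\Z_4$ \cite{Ke} and $\pi_{10}(E_6)=0$ \cite{Mi}.
\end{itemize}

\begin{prop}\label{rigid}
Let $q:G\to B$ be a map to a simply connected space. Suppose that $q$ is an isomorphism on $\pi_3$ and that $\Omega q$ has a right homotopy inverse which is an $H$-map. Then either $q$ is a rational equivalence, or $G=\Spin(8)$ and $H^*(B;\Q)$ is an exterior algebra on generators of degrees $3,7,11$.
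\end{prop}

\begin{proof}
Let $\Phi$ be the homotopy fiber of $q$, let $Y=\Omega\Phi$, and let $s$ be the given right inverse. The exact homotopy sequence splits, so $\pi_j(\Phi)$ is a direct summand of $\pi_j(G)$, and $\Phi$ is $3$-connected. Let $\mu(e)$ be the rank of $\pi_{2e+1}(\Phi)$. Then $\mu(1)=0$. We must show that $\mu=0$, or that $G=\Spin(8)$ and $\mu(3)=1$ is the only non-zero value.

The product of $Y\to\Omega G$ and $s$ is a weak equivalence $Y\times\Omega B\to\Omega G$. Hence $H_*(Y;\Z)$ is torsion free, with Poincar\'e series $\prod_e(1-t^{2e})^{-\mu(e)}$. Both maps are $H$-maps and $H_*(\Omega G;\Z)$ is commutative, so
$$H_*(\Omega G;\Z)\cong H_*(Y;\Z)\otimes H_*(\Omega B;\Z)$$
as Hopf algebras.

Let $p$ be a prime for which $G$ has no torsion. The indecomposables of $H_*(Y;\Z_{(p)})$ are a direct summand of a free module, by (A). So they are free, of rank $\mu(e)$ in degree $2e$. Dualizing modulo $p$ we get a decomposition
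$$QH^{2e+1}(G;\F_p)\cong PH^{2e}(Y;\F_p)\oplus PH^{2e}(\Omega B;\F_p),$$
which is compatible with $\mathcal P^1$ and whose first summand has dimension $\mu(e)$. Consequently, for $f=e+p-1$,
\begin{equation}\label{link}
\mu(e)=0\ \Longrightarrow\ \mu(f)\le\dim\big(QH^{2f+1}(G;\F_p)/\mathcal P^1QH^{2e+1}(G;\F_p)\big).
\end{equation}

Let $G$ be classical and let $f\ge2$ be the exponent of one of the classes $x_{2f+1}$ in (B). By Bertrand's postulate there is a prime $p$ with $(f+1)/2<p\le f$. Then $e=f-p+1$ satisfies $1\le e<(f+1)/2<p$. If $f$ is odd, so are $p$ and $e$. By (B), $x_{2f+1}$ is in the image of $\mathcal P^1$. For $\Spin(2n)$ we also have $e<n-1$. So induction on $f$ and \eqref{link} show that $\mu=0$, except that $\mu(n-1)=1$ is possible for $G=\Spin(2n)$, $n\ge4$.

If $G$ is exceptional, (C) and \eqref{link} with $e=1$ show that $\mu$ can be non-zero only at $4$ and $8$ for $E_6$, and at $9$ for $E_7$.

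Suppose that $\mu(4)\neq0$. Then $G$ is $\Spin(10)$ or $E_6$. The simply connected space $Y$ has the homology of $S^8$ in degrees less than $16$. So $\pi_9(Y)=\Z_2$ is a direct summand of $\pi_{10}(G)$, which contradicts (D).

In all remaining cases with $\mu\neq0$ there is a single exponent $a$ with $\mu(a)\neq0$. It satisfies $\mu(a)=1$, and $a=3$ or $a\ge5$. The homology of $Y$ is $\Z$ in the degrees divisible by $2a$, and zero otherwise. Let $y$ and $z$ be generators in degrees $2a$ and $4a$, with dual cohomology classes $u$ and $v$. Write $y^2=\alpha z$ and $u^2=\lambda v$. Since $y$ is primitive, the coefficient of $y\otimes y$ in the coproduct of $y^2$ is $2$. Thus $\alpha\lambda=2$.

If $\lambda=\pm1$, the $4a$-skeleton $S^{2a}\cup e^{4a}$ of $Y$ has Hopf invariant one. By Adams \cite{Ad} this requires $2a\in\{2,4,8\}$, which is not the case. So $\alpha=\pm1$. Then a generator $S^{2a+1}\to\Phi$ of $\pi_{2a+1}(\Phi)$ induces a map $\Omega S^{2a+1}\to Y$ which is a homology isomorphism in degrees less than $6a$. It is therefore an isomorphism on $\pi_{4a}$, and so $\pi_{4a+1}(S^{2a+1})$ injects into $\pi_{4a+1}(G)$. Whitehead products vanish in $G$, so the Whitehead square of the identity of $S^{2a+1}$ is zero. By \cite{Ad} again, $2a+1=7$. Hence $G=\Spin(8)$, and $B$ has rational homotopy of rank one in degrees $3,7,11$ and zero otherwise. Its minimal model has zero differential for degree reasons.
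\end{proof}

\section{The isometry group}\label{isometries}

Let $M$ be a closed Riemannian manifold homotopy equivalent to a compact simple Lie group $G$. Its universal cover $\widetilde M$ is closed and homotopy equivalent to the universal cover $\widetilde G$ of $G$. In particular $H^4(\widetilde M;\R)=0$, so Section \ref{large} applies to $\widetilde M$. A finite cover $K=K_0\times K_1\times\cdots\times K_s$ of $\Iso_0(M)$, of the form considered in Lemma \ref{count}, acts isometrically and almost effectively on $\widetilde M$. This action commutes with the deck transformations.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that some factor $K_i$ acts thinly on $\widetilde M$. Proposition \ref{construction} gives a map $q:\widetilde M\to B$ which satisfies the hypotheses of Proposition \ref{rigid}, and $B$ has no rational cohomology in degree $\dim G$. This is impossible, since $\widetilde G\ne\Spin(8)$.

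By Proposition \ref{thin}, we therefore have $\eps_i<0$ whenever $\gl_i\ne0$. Lemma \ref{count} gives $\dim K\le2\dim K/L=2(\dim G-c)$.

If $\dim K=2\dim G$, the same lemma shows that $\widetilde M$ is a semisimple group $A$ and that the metric is bi-invariant. Since $\pi_3(A)=\Z$, the group $A$ is simple. The deck transformations commute with left and right translations, so they form a central subgroup $\Gamma$. Thus $M$ is the simple group $A/\Gamma$ with a bi-invariant metric. Homotopy equivalent compact simple Lie groups are isomorphic, by Baum and Browder \cite{BB}. Hence $A/\Gamma\cong G$. The converse is clear.
\end{proof}

\subsection{The groups of type $D_4$}

Regard $S^7$ as the set of unit octonions and $\SO(7)$ as the stabilizer of $1$ in $\SO(8)$, and let $\ell_u$ be left multiplication by $u$. The map $(u,h)\mapsto\ell_u\circ h$ is a diffeomorphism from $S^7\times\SO(7)$ to $\SO(8)$, and it carries $(-u,h)$ to $-\ell_u\circ h$. So $\Spin(8)$, $\SO(8)$ and $\operatorname{PSO}(8)$ are diffeomorphic to $S^7\times\Spin(7)$, $S^7\times\SO(7)$ and $\R P^7\times\SO(7)$, respectively. By triality these are all the groups of type $D_4$. The product metrics have isometry groups of dimension $28+42=70$.

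\begin{proof}[Proof of Theorem \ref{D4}]
In view of the above we only need the upper bound and its equality case. We may assume that $M$ is simply connected and that $\dim K\ge70$. Then $\sum\eps_i\ge14$, by \eqref{excess}.

By Propositions \ref{construction} and \ref{rigid}, every thin action of a group $K'$ on $M$ satisfies
\begin{equation}\label{21}
H^{21}(M_{\reg}/K';\Q)\ne0 .
\end{equation}
In particular its orbits have dimension at most $7$. By the table, a factor with $\eps_i>0$ must then be one of the following.
\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{c|cccc|ccc}
$\gk_i$&$\so(5)$&$\so(6)$&$\so(7)$&$\gg_2$&$\so(8)$&$\so(7)$&$\su(4)$\\
$K_i/L_i$&$S^4$&$S^5$&$S^6$&$S^6$&$S^7$&$S^7$&$S^7$\\
$\eps_i$&$2$&$5$&$9$&$2$&$14$&$7$&$3$
\end{tabular}
\end{center}

Suppose that none of the last three columns occurs. Then at least two factors, say $K_1$ and $K_2$, have $\eps_i>0$ and $K_i/L_i=S^{n_i}$ with $4\le n_i\le6$. We claim that $K_1\times K_2$ acts thinly.

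The algebra $\gl_i$ is maximal and self-normalizing in $\gk_i$, so every isotropy algebra $\gh_i$ of $K_i$ is $\gk_i$ or a conjugate of $\gl_i$. The projection to $\gk_i$ of the corresponding isotropy algebra of $K_1\times K_2$ normalizes $\gh_i$. Hence that isotropy algebra is $\gh_1\oplus\gh_2$. If $\gh_i\neq\gk_i$, then $\gh_i$ acts trivially on the slice. If $\gh_i=\gk_i$, the proof of Proposition \ref{thin} shows that the non-trivial part of $T_xM$ under $\gk_i$ is a single copy of $\R^{n_i+1}$. This representation is of real type, so the isotropy algebra of the other factor acts trivially on it. Thus every slice of $K_1\times K_2$ is the sum of a trivial representation and of none, one or both of the $\R^{n_i+1}$. This gives (T1). Condition (T2) is clear, since $W$ is trivial. But the orbits have dimension $n_1+n_2\ge8$, a contradiction.

So we may assume that $\eps_1>0$ and $K_1/L_1=S^7$. For the action of $K_1$, the connected orbifold $M_{\reg}/K_1$ has dimension $21$. By \eqref{21} it is compact, and hence $M_{\reg}=M$. By \eqref{regular}, $M=(S^7\times F)/W$, where $W$ is trivial, or $\gk_1=\su(4)$ and $W=\Un(1)$.

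The group $W$ acts freely on $F$. Indeed, if $W=\Un(1)$, the circle bundle $S^7\times F\to M$ is trivial because $H^2(M;\Z)=0$, whereas its restriction to an orbit $S^7/\Z_n$ with $n>1$ would be non-trivial. Hence $X=M/K_1$ is a closed $21$-manifold, and the map $q$ of Proposition \ref{construction} can be identified with the $S^7$-bundle $M\to X$. In particular $X$ is simply connected, $\pi_3(X)=\Z$ and $H^4(X;\R)=0$.

Consider the action of $K$ on $X$. The identity component of its kernel is $K_1\times K''$, where $K''$ commutes with $K_1$ and preserves each $K_1$-orbit. On each orbit, $K''$ acts through a homomorphism to $W$. This homomorphism depends continuously on the orbit, so it is constant, and $\dim K''\le\dim W$. Thus the kernel has dimension at most $28$, with equality only for $\gk_1=\so(8)$.

No simple factor of $K$ acts thinly on $X$. Otherwise we would get a map $X\to B'$ as in Proposition \ref{construction}, with $H^j(B';\Q)=0$ for $j\ge21$, and the composite $M\to X\to B'$ would contradict Proposition \ref{rigid}. By Proposition \ref{thin} and Lemma \ref{count}, the group induced by $K$ on $X$ has dimension at most $42$. Therefore $\dim K=70$, $K_1=\Spin(8)$, and $X$ is a simple group $A$ of dimension $21$.

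Now $W$ is trivial, so $M=S^7\times A$ with the product action of $\Spin(8)\times A\times A$. The isotropy representation has two inequivalent irreducible summands. Hence the metric is the product of a round and a bi-invariant one. Finally, $A$ is $\Spin(7)$ or $\Sp(3)$, and the second is excluded because $\pi_4(\Sp(3))=\Z_2$ while $\pi_4(\Spin(8))=0$.
\end{proof}

Corollary \ref{degree} follows at once from Theorems \ref{main} and \ref{D4}.

\begin{nota}
The bound $\dim K\le2\dim K/L$ obtained above holds for every compact connected group acting almost effectively on a compact simple Lie group not of type $D_4$. That is, the dimension of the principal isotropy group never exceeds that of the principal orbit.
\end{nota}

\begin{nota}
Theorem \ref{split} applies to every simply connected compact Lie group, but our proof of Proposition \ref{rigid} uses simplicity. For a product, different primes could split off different factors. We do not determine here the degree of symmetry of the non-simple groups.
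\end{nota}

\end{document}
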